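\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}

\begin{document}

\title[Algebraic hyperbolicity in positive characteristic]{Algebraic hyperbolicity of general hypersurfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, over any algebraically closed field, a general hypersurface of degree $d\geq(2400n^2)^2$ in a smooth projective variety of dimension $n$ is algebraically hyperbolic, and so is its complement. This is the algebraic form of Kobayashi's conjecture in positive characteristic. The bound does not depend on the characteristic, and the conclusion holds on a Zariski open set, so it applies over $\overline{\mathbb F}_p$.
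\end{abstract}
\maketitle

\section{Introduction}

Clemens \cite{Cl} showed that a curve of geometric genus $g$ and degree $e$ on a very general complex hypersurface of degree $d$ in ${\mathbb P}^n$ satisfies
\begin{equation}\label{clemens}
2g-2\geq(d-2n+1)e.
\end{equation}
For $d\geq 2n$ the hypersurface is therefore {\em algebraically hyperbolic\/} in the sense of Demailly \cite{De}: the ratio $(2g-2)/e$ has a positive lower bound. Refinements were given by Ein \cite{E}, Xu \cite{Xu}, and Voisin \cite{V}. Analogues for the complement of the hypersurface are due to Chen \cite{Ch} and Pacienza and Rousseau \cite{PR}. Kobayashi's conjecture, proved for large $d$ by Siu \cite{Si} and Brotbek \cite{Br}, allows ``very general'' to be replaced by ``general.'' Brotbek and Deng \cite{BDe} treated the complement, and B\'erczi and Kirwan \cite{BK} obtained a bound on $d$ that is polynomial in $n$.

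Much less is known in characteristic $p$, where smooth hypersurfaces of arbitrarily large degree can be unirational \cite{SK}. The proof of \eqref{clemens} differentiates a family of curves with respect to the coefficients of the hypersurface, and it breaks down if the family exists only after an inseparable base change. Nor is it enough to exhibit one algebraically hyperbolic example, because a curve of large degree can specialize to an inseparable cover of a curve of small degree.

Riedl and Woolf \cite{RW} proved in characteristic $p$ that a very general hypersurface of degree $d\geq 2n-1$ contains no rational curve, and Smith \cite{Sm} gave a lower bound for the covering gonality of a very general hypersurface. These results do not bound the degree of a curve by its genus, and they give no information over $\overline{\mathbb F}_p$. For complete intersections of large degree and codimension at least $n/2$ one can use the ampleness of the cotangent bundle (Xie \cite{Xi}, Brotbek and Darondeau \cite{BDa}). Church \cite{Chu} explains why Bogomolov's method for bounding curves fails in characteristic $p$ and gives a substitute for certain product-quotient surfaces. To our knowledge, the algebraic hyperbolicity of general, or even very general, hypersurfaces of large degree has remained open in characteristic $p$. We prove it here.

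Let $k$ be an algebraically closed field of any characteristic. Let $Y$ be a smooth projective variety of dimension $n\geq2$ over $k$, and let $L$ be a very ample line bundle on $Y$. The letter $C$ always denotes a smooth connected projective curve. Put
\[ c_n=(1200n^2)^2. \]

\begin{theorem}\label{main}
Let $d\geq4c_n$. There is a nonempty Zariski open set $U\subseteq H^0(Y,L^d)$ with the following property. Let $F\in U$ and let $X\subseteq Y$ be the hypersurface $F=0$. Let $C$ have genus $g$, let $f:C\to Y$ be a morphism with $df\neq0$, and put $e=\deg f^*L$.

{\rm (a)} If $f(C)\subseteq X$, then
\[ 2g-2\geq\frac{d}{c_n}\,e. \]

{\rm (b)} If $f(C)\not\subseteq X$, then
\[ 2g-2+{\rm card}\,f^{-1}(X)\geq\frac{d}{c_n}\,e, \]
where points are counted without multiplicity.
\end{theorem}

The normalization map of an integral curve in $Y$ has nonzero differential. Thus $X$ is algebraically hyperbolic, and in particular it contains no curve of geometric genus $0$ or $1$. Taking $k=\overline{\mathbb F}_p$ gives two diophantine consequences.

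\begin{corollary}\label{finite}
Suppose that $Y$, $L$, and $F\in U$ are defined over ${\mathbb F}_q$. Let $K$ be a function field in one variable with field of constants ${\mathbb F}_q$. Then $X(K)$ is a finite union of orbits of the Frobenius endomorphism of $X$.
\end{corollary}

\begin{corollary}\label{random}
Fix a prime $p$ and integers $n\geq2$, $h\geq1$, and $d\geq4c_n$. Consider the forms of degree $d$ in $n$ variables whose coefficients are polynomials of degree at most $hd$ in ${\mathbb F}_q[t]$. The proportion of these forms that have a nontrivial zero over ${\mathbb F}_q(t)$ is $O(1/q)$ as $q$ runs through the powers of $p$.
\end{corollary}

Corollary \ref{random} is an analogue, for fixed height and large $q$, of the conjecture of Poonen and Voloch \cite{PV} that most hypersurfaces of general type over ${\mathbb Q}$ have no rational point.

{\bf Remark 1.} The hypothesis $df\neq0$ cannot be dropped in characteristic $p$, since composing $f$ with a Frobenius map multiplies $e$ by $p$ and leaves the left-hand sides unchanged. For $Y={\mathbb P}^n$, plane sections of $X$ and general lines show that the factor $d/c_n$ has the correct order of growth in $d$. We do not obtain the constant in \eqref{clemens} or the range $d\geq2n$.

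{\bf Remark 2.} The outline of the proof is Brotbek's \cite{Br}, extended to complements in \cite{BDe}. One proves that a Wronskian line bundle is positive for a single hypersurface whose equation involves high powers, and then uses the openness of ampleness. We compactify jets by punctual subschemes, as in B\'erczi \cite{Be}, and we use Hasse derivatives, as in St\"ohr and Voloch \cite{SV}. The new step is the choice of the hypersurface. Its equation is a sum of binary forms with variable coefficients, indexed by the edges of an expander graph. For such an equation, the elementary Lemma~\ref{binary} replaces the theorem of Nakamaye used in \cite{Br}. It holds in every characteristic and leads to a polynomial bound.

\section{Spaces of punctual subschemes}

In this section we construct a projective scheme $J_F$ for each section $F$ of $L^d$ and state the ampleness result from which Theorem \ref{main} will follow. Put
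\[ \nu=240n^2, \]
so that $c_n=25\nu^2$. We assume from now on that $d\geq100\nu^2$.

Let ${\rm Hilb}^\nu(Y)$ be the Hilbert scheme of subschemes of $Y$ of length $\nu$. Let $H^\circ\subseteq Y\times{\rm Hilb}^\nu(Y)$ be the set of pairs $(x,Z)$ such that $Z$ is supported at $x$ and is isomorphic to ${\rm Spec}\,k[t]/(t^\nu)$. Let $H$ be the closure of $H^\circ$, with its reduced structure.

\begin{lemma}\label{dim}
We have $\dim H\leq n\nu$. For every $(x,Z)\in H$, the scheme $Z$ is supported at $x$.
\end{lemma}

\begin{proof}
Cover $Y$ by finitely many open sets $W$ carrying \'etale coordinates $y_1,\dots,y_n$. If $(x,Z)\in H^\circ$ and $x\in W$, then for some $i$ the function $t=y_i-y_i(x)$ generates the maximal ideal of ${\mathcal O}_Z$. Near $x$ the scheme $Z$ is then defined by equations
\[ t^\nu=0,\qquad y_j-y_j(x)=\varphi_j(t)\quad(j\neq i), \]
where the $\varphi_j$ are polynomials of degree $<\nu$ without constant term. Hence $H^\circ$ is covered by the images of finitely many morphisms from varieties $W\times{\mathbb A}^{(n-1)(\nu-1)}$. It follows that $\dim H\leq n+(n-1)(\nu-1)\leq n\nu$.

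The universal subscheme is flat over $H$, so its projection to $H$ is open. The pairs $(x,Z)$ for which $Z$ has a point other than $x$ therefore form an open subset of $H$. This subset does not meet $H^\circ$, so it is empty.
\end{proof}

Let ${\mathcal V}_m$ be the vector bundle of rank $\nu$ on $H$ whose fiber at $(x,Z)$ is $H^0(Z,L^m)$. A subscheme of length $\nu$ of a projective space imposes independent conditions on forms of degree $m\geq\nu-1$, and it is cut out by forms of degree $\nu$. Since $L$ is very ample, the restriction map
\begin{equation}\label{onto}
H^0(Y,L^m)\longrightarrow H^0(Z,L^m)
\end{equation}
is surjective for $m\geq\nu$, and for $m=\nu$ its kernel determines $Z$.

Let $J\to H$ be the bundle of lines in ${\mathcal V}_d$. Its points are triples $(x,Z,w)$, where $w$ is a one-dimensional subspace of $H^0(Z,L^d)$. Let ${\mathcal Q}$ be the bundle of rank $\nu-1$ on $J$ with fiber $H^0(Z,L^d)/w$. We keep the names $L$ and ${\mathcal V}_m$ for the pullbacks of these bundles to $J$, and we write ${\rm Pic}(J)\otimes{\mathbb Q}$ additively. Put
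\begin{equation}\label{theta}
\Theta=\det{\mathcal Q}+\det{\mathcal V}_\nu-(\nu-1)d\,L.
\end{equation}

\begin{lemma}\label{ample}
The class $\det{\mathcal V}_\nu$ is nef on $J$, and the class $\Theta+\big((\nu-1)d+1\big)L$ is ample on $J$.
\end{lemma}

\begin{proof}
By \eqref{onto}, the bundles ${\mathcal V}_\nu$ and ${\mathcal Q}$ are generated by $H^0(Y,L^\nu)$ and $H^0(Y,L^d)$, respectively. This gives the first assertion. It also gives a morphism from $J$ to the product of $Y$ and two Grassmannians. The first two factors determine $(x,Z)$ and the third then determines $w$, so the morphism is injective on points and hence finite. The class $L+\det{\mathcal V}_\nu+\det{\mathcal Q}$ is the pullback of an ample class under it.
\end{proof}

A section $F\in H^0(Y,L^d)$ induces a section of ${\mathcal Q}$. Let $J_F\subseteq J$ be its zero scheme. The points of $J_F$ are the triples $(x,Z,w)$ with $F|_Z\in w$.

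\begin{theorem}\label{precise}
There is a nonempty Zariski open set $U\subseteq H^0(Y,L^d)$ such that
\[ \Theta-\bigg(\nu^2+\frac{d}{25}\bigg)L \]
is ample on $J_F$ for all $F\in U$.
\end{theorem}

We prove Theorem \ref{precise} in Sections 3--6 and deduce the results of the Introduction in Section 7.

\section{Degree estimates}

We need three facts about sheaves on a curve. The degree of a coherent sheaf ${\mathcal F}$ on $C$ is $\chi({\mathcal F})-{\rm rank}({\mathcal F})\chi({\mathcal O}_C)$. It is additive in exact sequences. A globally generated sheaf has degree $\geq0$, and a subsheaf of a trivial bundle has degree $\leq0$. For $\varphi\in k(C)^\times$ we write $\deg\varphi$ for the degree of the divisor of poles of $\varphi$. We do not assume that $\varphi$ is separable.

\begin{lemma}\label{binary}
Let ${\mathcal K}\subseteq{\mathcal O}_C^{\delta+1}$ be a subbundle of rank $\rho$ whose generic fiber contains the vector $(1,\varphi,\dots,\varphi^\delta)$, where $\varphi\in k(C)^\times$. Then
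\[ \deg{\mathcal K}\leq-(\delta+1-\rho)\deg\varphi. \]
\end{lemma}

\begin{proof}
The annihilator ${\mathcal K}^\perp$ of ${\mathcal K}$ in the dual trivial bundle has rank $\delta+1-\rho$ and the same degree as ${\mathcal K}$. Regard $\varphi$ as a morphism to ${\mathbb P}^1$ and identify the dual bundle with $H^0({\mathbb P}^1,{\mathcal O}(\delta))\otimes{\mathcal O}_C$. By hypothesis ${\mathcal K}^\perp$ lies in the kernel of the evaluation map
\[ H^0({\mathbb P}^1,{\mathcal O}(\delta))\otimes{\mathcal O}_C\longrightarrow\varphi^*{\mathcal O}(\delta). \]
A binary form vanishes at a point exactly when it is divisible by the linear form vanishing there, so this kernel is $\varphi^*{\mathcal O}(-1)^{\oplus\delta}$. Thus ${\mathcal K}^\perp\otimes\varphi^*{\mathcal O}(1)$ is a subsheaf of a trivial bundle and has degree $\leq0$.
\end{proof}

For the rest of this section we fix a morphism $C\to J$. It gives a morphism $x:C\to Y$ and a subscheme $Z\subseteq C\times Y$ that is finite and flat of degree $\nu$ over $C$. We denote the pullbacks of ${\mathcal V}_m$ and ${\mathcal Q}$ to $C$ by the same letters.

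By Lemma \ref{dim}, $Z_{\rm red}$ is the graph of $x$. Let ${\mathcal N}$ be its ideal in the algebra ${\mathcal V}_0$. The generic fiber of ${\mathcal V}_0$ is a local $k(C)$-algebra of length $\nu$, and ${\mathcal V}_0$ is torsion free. Therefore
\begin{equation}\label{nil}
{\mathcal N}^\nu=0.
\end{equation}

\begin{lemma}\label{sub}
Let $m\leq d-2\nu$ and put ${\mathcal W}={\mathcal Q}\otimes x^*L^{-m}$. Every coherent subsheaf of ${\mathcal W}$ has degree at most $\deg{\mathcal W}$.
\end{lemma}

\begin{proof}
Filter ${\mathcal V}_d\otimes x^*L^{-m}$ by the powers of ${\mathcal N}$. The conormal bundle of the graph of $x$ is $x^*\Omega_Y$, so by \eqref{nil} the graded pieces are quotients of
\[ {\rm Sym}^j(x^*\Omega_Y)\otimes x^*L^{d-m},\qquad0\leq j<\nu. \]
Since $L$ is very ample, $\Omega_Y\otimes L^2$ is globally generated. As $d-m\geq2j$, all the graded pieces are globally generated. Every quotient of ${\mathcal W}$ inherits a finite filtration with globally generated graded pieces, and so has degree $\geq0$.
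\end{proof}

Restriction to $Z$ turns a section of $L^d$ on $Y$ into a section of ${\mathcal V}_d$ on $C$. High powers remain divisible after this operation.

\begin{lemma}\label{divide}
Let $\ell,\ell'\in H^0(Y,L)$, let $A,B\geq0$, and let $G\in H^0(Y,L^{d-2\nu-A-B})$. Let $s\in H^0(C,{\mathcal V}_d)$ be the section induced by $G\,\ell^{\nu+A}(\ell')^{\nu+B}$. If $x^*\ell=0$ or $x^*\ell'=0$, then $s=0$. Otherwise
\[ s=(x^*\ell)^A(x^*\ell')^B\sigma\quad\text{for some }\sigma\in H^0(C,{\mathcal V}_d\otimes x^*L^{-A-B}). \]
\end{lemma}

\begin{proof}
Both assertions are local on $C$, so we may trivialize $L$ on an open set $W\subseteq Y$ and work over $x^{-1}(W)$. In ${\mathcal V}_0$ we then have $\ell=\alpha+\eta$, with $\alpha=x^*\ell\in{\mathcal O}_C$ and $\eta\in{\mathcal N}$. By \eqref{nil},
\[ \ell^{\nu+A}=\sum_{j=0}^{\nu-1}\binom{\nu+A}{j}\alpha^{\nu+A-j}\eta^j\in\alpha^{A+1}{\mathcal V}_0. \]
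The same argument applies to $\ell'$.
\end{proof}

\section{A lemma on pencils}

The goal of this section is to find $30n$ pencils in $|L|$ such that, on any curve in $Y$, one of them has degree at least one sixth of the degree of the curve.

We use the following theorem of Marcus, Spielman, and Srivastava \cite{MSS}. For every $D\geq3$ and every positive even $M$, there is a $D$-regular bipartite multigraph on $M$ vertices whose adjacency eigenvalues, apart from one copy each of $D$ and $-D$, have absolute value at most $2\sqrt{D-1}$.

Fix such a multigraph with $D=10$ and vertex set $I=\{1,\dots,6n\}$. Its set of edges $E$ has $30n$ elements. For $T\subseteq I$, let $\partial T$ be the number of edges with exactly one end in $T$. On the orthogonal complement of the constants, the eigenvalues of the Laplacian are at least $10-6=4$. Applying this to the characteristic function of $T$ minus its mean gives
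\begin{equation}\label{expand}
\partial T\geq4\,\lvert T\rvert\,\frac{6n-\lvert T\rvert}{6n}.
\end{equation}

Choose sections $\ell_i\in H^0(Y,L)$, $i\in I$, such that no $n+1$ of them have a common zero on $Y$. A general choice has this property.

\begin{lemma}\label{pencil}
Let $x:C\to Y$ be a nonconstant morphism and put $e=\deg x^*L$. There is an edge, with ends $i$ and $j$, such that $x^*\ell_i\neq0$, $x^*\ell_j\neq0$, and
\[ \deg(x^*\ell_i/x^*\ell_j)\geq e/6. \]
\end{lemma}

\begin{proof}
Let $I_0=\{i\in I\mid x^*\ell_i=0\}$ and put $s=\lvert I_0\rvert$, so that $s\leq n$. For $i\notin I_0$ and $P\in C$, let $m_i(P)$ be the order of vanishing of $x^*\ell_i$ at $P$. For each integer $t\geq1$ set
\[ T(P,t)=\{i\in I\setminus I_0\mid m_i(P)\geq t\}. \]
The choice of the $\ell_i$ gives $\lvert T(P,t)\rvert\leq n-s$. Since $\sum_Pm_i(P)=e$, we have $\sum_{P,t}\lvert T(P,t)\rvert=(6n-s)e$. From \eqref{expand} we get
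\begin{equation}\label{lower}
\sum_{P,t}\partial T(P,t)\geq\frac{4(5n+s)(6n-s)}{6n}\,e\geq20ne,
\end{equation}
because $(5n+s)(6n-s)=30n^2+s(n-s)$.

We now compute the left-hand side of \eqref{lower} edge by edge. An edge with both ends in $I_0$ contributes $0$. An edge with exactly one end in $I_0$ contributes $e$, and there are at most $10n$ such edges. An edge with ends $i,j\notin I_0$ contributes
\[ \sum_P\lvert m_i(P)-m_j(P)\rvert=2\deg(x^*\ell_i/x^*\ell_j). \]
Hence the sum of $\deg(x^*\ell_i/x^*\ell_j)$ over the edges of the last kind is at least $5ne$. There are at most $30n$ of them, and the lemma follows.
\end{proof}

\section{A special hypersurface}

We now construct one section $F_0$ for which $\Theta$ can be estimated on $J_{F_0}$. Put $\delta=4n-1$ and write
\begin{equation}\label{division}
d=r\delta+b,\qquad3\nu\leq b<3\nu+\delta,
\end{equation}
with $r$ a positive integer. Order the two ends of each edge. For an edge $\beta$ with ends $i,j$ and for $0\leq u\leq\delta$, set
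\[ \mu_{\beta,u}=\ell_i^{\,\nu+ru}\,\ell_j^{\,\nu+r(\delta-u)}. \]
We say that $\beta$ is {\em active at\/} a point $x\in Y$ if neither $\ell_i$ nor $\ell_j$ vanishes at $x$.

\begin{lemma}\label{generic}
There are sections $G_{\beta,u}\in H^0(Y,L^{b-2\nu})$, for $\beta\in E$ and $0\leq u\leq\delta$, with the following property. For every $(x,Z)\in H$, the linear relations among the elements
\[ (G_{\beta,u}\,\mu_{\beta,u})|_Z\in H^0(Z,L^d),\qquad\text{$\beta$ active at $x$,}\quad0\leq u\leq\delta, \]
form a vector space of dimension at most $2n-1$.
\end{lemma}

\begin{proof}
Let $S$ be the affine space of all families $(G_{\beta,u})$. For a nonempty subset $E'\subseteq E$, let $H_{E'}\subseteq H$ be the locally closed set on which the active edges are exactly those of $E'$. Put $N=(\delta+1)\lvert E'\rvert$. Then $4n\leq N\leq120n^2=\nu/2$.

Fix $(x,Z)\in H_{E'}$. The elements in the statement are the columns of a $(\nu\times N)$-matrix that depends linearly on the point of $S$. For $\beta\in E'$, the section $\mu_{\beta,u}$ is nowhere zero on $Z$. Since $b-2\nu\geq\nu$, the surjectivity of \eqref{onto} shows that every matrix occurs. The matrices with kernel of dimension at least $2n$ form a closed set of codimension
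\[ 2n(\nu-N+2n)>n\nu. \]
By Lemma \ref{dim}, the closed subset of $H_{E'}\times S$ on which the kernel has dimension at least $2n$ is of dimension less than $\dim S$. Its image in $S$ is therefore not dense. There are finitely many $E'$, so some point of $S$ lies outside all these images.
\end{proof}

Fix such sections and define
\begin{equation}\label{F0}
F_0=\sum_{\beta\in E}\sum_{u=0}^\delta G_{\beta,u}\,\mu_{\beta,u}\in H^0(Y,L^d).
\end{equation}

\begin{proposition}\label{key}
Let $C\to J_{F_0}$ be a morphism for which $x:C\to Y$ is nonconstant, and put $e=\deg x^*L$. Then
\[ \deg({\mathcal Q}\otimes x^*L^{-r\delta})\geq\frac{nr}{3}\,e. \]
\end{proposition}

\begin{proof}
Put ${\mathcal W}={\mathcal Q}\otimes x^*L^{-r\delta}$ and $y_i=(x^*\ell_i)^r$. Let $E'$ be the set of edges whose ends $i,j$ satisfy $y_i\neq0$ and $y_j\neq0$. By Lemma \ref{divide}, the terms of \eqref{F0} with $\beta\notin E'$ induce the zero section of ${\mathcal V}_d$. For $\beta\in E'$ with ends $i,j$, the term $G_{\beta,u}\mu_{\beta,u}$ induces $y_i^uy_j^{\delta-u}\sigma_{\beta,u}$, where
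\[ \sigma_{\beta,u}\in H^0(C,{\mathcal V}_d\otimes x^*L^{-r\delta}). \]
The images of the $\sigma_{\beta,u}$ in ${\mathcal W}$ define a homomorphism
\[ \psi:\bigoplus_{\beta\in E'}{\mathcal O}_C^{\delta+1}\longrightarrow{\mathcal W}. \]
We record three properties of its kernel ${\mathcal K}$.

First, Lemma \ref{sub} applies to the image of $\psi$, since $r\delta\leq d-2\nu$. This gives
\begin{equation}\label{degK}
\deg{\mathcal K}=-\deg({\rm im}\,\psi)\geq-\deg{\mathcal W}.
\end{equation}

Second, let $P$ be a general point of $C$. The edges active at $x(P)$ are those of $E'$, and $\sigma_{\beta,u}(P)$ agrees with $(G_{\beta,u}\mu_{\beta,u})|_{Z_P}$ up to a nonzero scalar. By Lemma \ref{generic}, these vectors satisfy at most $2n-1$ independent relations. Passing to the quotient by the line $w$ adds at most one more. Hence
\begin{equation}\label{rankK}
{\rm rank}\,{\mathcal K}\leq2n.
\end{equation}

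Third, $F_0$ induces the zero section of ${\mathcal Q}$ on $C$, because $C$ maps to $J_{F_0}$. If we trivialize $x^*L$ at the generic point of $C$, this says that the generic fiber of ${\mathcal K}$ contains the vector with entries $y_i^uy_j^{\delta-u}$.

Now let $\beta\in E'$ be an edge given by Lemma \ref{pencil}, with ends $i,j$. Put $\varphi=y_i/y_j$, so that $\deg\varphi\geq re/6$. Project ${\mathcal K}$ to the summand ${\mathcal O}_C^{\delta+1}$ indexed by $\beta$, and let ${\mathcal K}_\beta$ be the saturation of the image. The kernel of the projection is a subsheaf of a trivial bundle, and saturation does not lower the degree. Therefore $\deg{\mathcal K}_\beta\geq\deg{\mathcal K}$.

The generic fiber of ${\mathcal K}_\beta$ contains $(1,\varphi,\dots,\varphi^\delta)$, and its rank is at most $2n$ by \eqref{rankK}. Since $\delta+1=4n$, Lemma \ref{binary} and \eqref{degK} give
\[ \deg{\mathcal W}\geq-\deg{\mathcal K}_\beta\geq2n\deg\varphi\geq\frac{nr}{3}\,e.\qedhere \]
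\end{proof}

\section{Proof of Theorem \ref{precise}}

We first prove ampleness for $F_0$ and then let $F$ vary. Put
\[ \kappa=\nu^2+\frac{d}{25},\qquad\kappa_0=\frac{d}{12}-\nu b. \]
Since $d\geq100\nu^2$ and $b<3\nu+4n$, we have
\begin{equation}\label{gap}
\kappa_0-\kappa=\frac{13d}{300}-\nu b-\nu^2>\frac{\nu^2}{3}-4n\nu>0.
\end{equation}

\begin{lemma}\label{nef}
The class $\Theta-\kappa_0L$ is nef on $J_{F_0}$.
\end{lemma}

\begin{proof}
Let $C$ be the normalization of an integral curve in $J_{F_0}$ and put $e=\deg x^*L$. If $x$ is constant, then $e=0$, and $\Theta$ has positive degree on $C$ by Lemma \ref{ample}. Otherwise we use \eqref{theta}, the nefness of $\det{\mathcal V}_\nu$, and Proposition \ref{key} to get
\begin{align*}
\deg\Theta&\geq\deg{\mathcal Q}-(\nu-1)de\\
&=\deg({\mathcal Q}\otimes x^*L^{-r\delta})-(\nu-1)be\\
&\geq\bigg(\frac{nr}{3}-(\nu-1)b\bigg)e.
\end{align*}
By \eqref{division} we have $nr/3\geq r\delta/12=(d-b)/12$, so the last expression is at least $\kappa_0e$.
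\end{proof}

By \eqref{gap}, the class $\Theta-\kappa L$ is a combination, with positive rational coefficients, of the nef class of Lemma \ref{nef} and the ample class of Lemma \ref{ample}. On a projective scheme the sum of a nef class and an ample class is ample (Kleiman \cite{Kl}). Thus $\Theta-\kappa L$ is ample on $J_{F_0}$.

The schemes $J_F$ are the fibers of a closed subscheme of $J\times H^0(Y,L^d)$, which is proper over the affine space $H^0(Y,L^d)$. For a proper morphism of noetherian schemes, a line bundle that is ample on one fiber is ample on all fibers over a neighborhood of that point \cite[Th\'eor\`eme 4.7.1]{EGA}. No flatness is required. Applying this to $25(\Theta-\kappa L)$ gives the desired open neighborhood $U$ of $F_0$.\qed

\section{Proof of Theorem \ref{main}}

It remains to lift a curve in $Y$ to $J_F$ and to bound the degree of $\Theta$ on the lift. Let $U$ be the set of Theorem \ref{precise}, with $0$ removed, and let $F\in U$. Let $f:C\to Y$, $g$, and $e$ be as in Theorem \ref{main}.

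Let $\Delta\subseteq C\times C$ be the subscheme defined by the $\nu$-th power of the ideal of the diagonal. Let
\[ {\mathcal P}_m={\rm pr}_{1*}\big({\mathcal O}_\Delta\otimes{\rm pr}_2^*f^*L^m\big) \]
be the bundle of principal parts of $f^*L^m$ of order $\nu-1$. It has a filtration with graded pieces $\omega_C^j\otimes f^*L^m$ for $0\leq j<\nu$, so
\begin{equation}\label{parts}
\deg{\mathcal P}_m=\nu me+\binom{\nu}{2}(2g-2).
\end{equation}
The section $f^*F$ defines a section $j(F)$ of ${\mathcal P}_d$.

\begin{lemma}\label{lift}
Let ${\mathcal M}\subseteq{\mathcal P}_d$ be a line subbundle containing $j(F)$. Then
\[ \frac{d}{25}\,e\leq\nu(\nu-1)(2g-2)+de-\deg{\mathcal M}. \]
\end{lemma}

\begin{proof}
Let $Z\subseteq C\times Y$ be the scheme-theoretic image of $\Delta$ under ${\rm id}\times f$. The direct image on $C$ of ${\mathcal O}_Z\otimes L^m$ is a subsheaf of ${\mathcal P}_m$. In particular it is torsion free, so $Z$ is finite and flat over $C$.

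Let $P$ be a point at which $df$ does not vanish. The map ${\mathcal O}_{Y,f(P)}\to{\mathcal O}_{C,P}/{\mathfrak m}_P^\nu$ is surjective, so by Nakayama's lemma the subsheaf equals ${\mathcal P}_m$ near $P$. It follows that $Z$ has degree $\nu$ over $C$, and that $(f(P),Z_P)\in H^\circ$ for all but finitely many $P$. Hence $(f,Z)$ defines a morphism $C\to H$. The pullback of ${\mathcal V}_m$ is a subsheaf of ${\mathcal P}_m$ of full rank.

Put $w={\mathcal V}_d\cap{\mathcal M}$. This is a line subbundle of ${\mathcal V}_d$, and it contains the section induced by $F$. It therefore lifts our morphism to a morphism $C\to J_F$. The pullback of ${\mathcal Q}$ is a subsheaf of ${\mathcal P}_d/{\mathcal M}$ of full rank. By \eqref{theta} and \eqref{parts},
\begin{align*}
\deg\Theta&\leq\deg{\mathcal P}_d-\deg{\mathcal M}+\deg{\mathcal P}_\nu-(\nu-1)de\\
&=\nu(\nu-1)(2g-2)+de-\deg{\mathcal M}+\nu^2e.
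\end{align*}
On the other hand, $\deg\Theta\geq(\nu^2+d/25)e$ by Theorem \ref{precise}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $f(C)\subseteq X$. Then $j(F)=0$, and we may take for ${\mathcal M}$ the last step $\omega_C^{\nu-1}\otimes f^*L^d$ of the filtration of ${\mathcal P}_d$. Lemma \ref{lift} gives
\[ \frac{d}{25}\,e\leq(\nu-1)^2(2g-2). \]
Since $c_n=25\nu^2$, this proves (a).

Suppose that $f(C)\not\subseteq X$, and let $m_P$ be the order of vanishing of $f^*F$ at $P$. In terms of a local parameter at $P$ and a local trivialization of $f^*L$, the components of $j(F)$ are the Hasse derivatives of $f^*F$ of orders $0,\dots,\nu-1$. Each of them vanishes at $P$ to order at least $m_P-\nu+1$. Let ${\mathcal M}$ be the saturation of the subsheaf generated by $j(F)$. Since $\sum_Pm_P=de$, we have
\[ \deg{\mathcal M}\geq de-(\nu-1)\,{\rm card}\,f^{-1}(X). \]
Lemma \ref{lift} now gives
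\begin{align*}
\frac{d}{25}\,e&\leq\nu(\nu-1)(2g-2)+(\nu-1)\,{\rm card}\,f^{-1}(X)\\
&\leq\nu(\nu-1)\big(2g-2+{\rm card}\,f^{-1}(X)\big),
\end{align*}
which proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Write $q=p^a$ and $K={\mathbb F}_q(C)$, and let $\Phi$ be the Frobenius endomorphism of $X$. The set $X({\mathbb F}_q)$ of constant points is finite. Any other point of $X(K)$ is a nonconstant morphism $C\to X$. It factors as $f\circ{\rm Fr}^j$, where ${\rm Fr}^j:C\to C^{(p^j)}$ is the relative Frobenius and $df\neq0$. Write $j=aj_1+j_0$ with $0\leq j_0<a$. Then $C^{(p^j)}=C^{(p^{j_0})}$ and
\[ f\circ{\rm Fr}^j=\Phi^{j_1}\circ f\circ{\rm Fr}^{j_0}. \]
Theorem \ref{main}(a) bounds $\deg f^*L$ in terms of the genus of $C$. For each $j_0$ there are only finitely many morphisms $C^{(p^{j_0})}\to X$ over ${\mathbb F}_q$ of bounded degree, so only finitely many points $f\circ{\rm Fr}^{j_0}$ occur.
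\end{proof}

\begin{proof}[Proof of Corollary \ref{random}]
Apply Theorem \ref{main} over $\overline{\mathbb F}_p$ with $Y={\mathbb P}^1\times{\mathbb P}^{n-1}$ and $L={\mathcal O}(h,1)$. The forms in question are the ${\mathbb F}_q$-points $F$ of the affine space $H^0(Y,L^d)$. A nontrivial zero of $F$ over ${\mathbb F}_q(t)$ gives a section $f:{\mathbb P}^1\to X$ of the first projection. Such a section has $df\neq0$ and $g=0$, so $F\notin U$ by Theorem \ref{main}(a). The complement of $U$ lies in the zero set of a fixed nonzero polynomial. If this polynomial has degree $D$, it vanishes on at most a proportion $D/q$ of the ${\mathbb F}_q$-points.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} G. B\'erczi, Tautological integrals on curvilinear Hilbert schemes. Geom. Topol. {\bf 21} (2017), 2897--2944.

\bibitem{BK} G. B\'erczi and F. Kirwan, Non-reductive geometric invariant theory and hyperbolicity. Invent. Math. {\bf 235} (2024), 81--127.

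\bibitem{Br} D. Brotbek, On the hyperbolicity of general hypersurfaces. Publ. Math. IH\'ES {\bf 126} (2017), 1--34.

\bibitem{BDa} D. Brotbek and L. Darondeau, Complete intersection varieties with ample cotangent bundles. Invent. Math. {\bf 212} (2018), 913--940.

\bibitem{BDe} D. Brotbek and Y. Deng, Kobayashi hyperbolicity of the complements of general hypersurfaces of high degree. Geom. Funct. Anal. {\bf 29} (2019), 690--750.

\bibitem{Ch} X. Chen, On algebraic hyperbolicity of log varieties. Commun. Contemp. Math. {\bf 6} (2004), 513--559.

\bibitem{Chu} B. Church, Obstructions to unirationality for product-quotient surfaces over $\overline{\mathbb F}_p$. arXiv:2508.14876.

\bibitem{Cl} H. Clemens, Curves on generic hypersurfaces. Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 19} (1986), 629--636.

\bibitem{De} J.-P. Demailly, Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials. Proc. Sympos. Pure Math. {\bf 62}, Part 2 (1997), 285--360.

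\bibitem{E} L. Ein, Subvarieties of generic complete intersections. Invent. Math. {\bf 94} (1988), 163--169.

\bibitem{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie. Publ. Math. IH\'ES {\bf 11} (1961).

\bibitem{Kl} S. Kleiman, Toward a numerical theory of ampleness. Ann. of Math. (2) {\bf 84} (1966), 293--344.

\bibitem{MSS} A. Marcus, D. Spielman, and N. Srivastava, Interlacing families IV: Bipartite Ramanujan graphs of all sizes. SIAM J. Comput. {\bf 47} (2018), 2488--2509.

\bibitem{PR} G. Pacienza and E. Rousseau, On the logarithmic Kobayashi conjecture. J. Reine Angew. Math. {\bf 611} (2007), 221--235.

\bibitem{PV} B. Poonen and J. F. Voloch, Random Diophantine equations. In: Arithmetic of higher-dimensional algebraic varieties, Progr. Math. {\bf 226}, Birkh\"auser, 2004, 175--184.

\bibitem{RW} E. Riedl and M. Woolf, Rational curves on complete intersections in positive characteristic. arXiv:1609.05958.

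\bibitem{SK} T. Shioda and T. Katsura, On Fermat varieties. T\^ohoku Math. J. {\bf 31} (1979), 97--115.

\bibitem{Si} Y.-T. Siu, Hyperbolicity of generic high-degree hypersurfaces in complex projective space. Invent. Math. {\bf 202} (2015), 1069--1166.

\bibitem{Sm} G. Smith, Covering gonalities of complete intersections in positive characteristic. arXiv:2005.08878.

\bibitem{SV} K.-O. St\"ohr and J. F. Voloch, Weierstrass points and curves over finite fields. Proc. London Math. Soc. (3) {\bf 52} (1986), 1--19.

\bibitem{V} C. Voisin, On a conjecture of Clemens on rational curves on hypersurfaces. J. Differential Geom. {\bf 44} (1996), 200--213.

\bibitem{Xi} S.-Y. Xie, On the ampleness of the cotangent bundles of complete intersections. Invent. Math. {\bf 212} (2018), 941--996.

\bibitem{Xu} G. Xu, Subvarieties of general hypersurfaces in projective space. J. Differential Geom. {\bf 39} (1994), 139--172.

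\end{thebibliography}

\end{document}
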